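\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\epsilon}

\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{lemA}{Lemma A}
\newtheorem*{lemB}{Lemma B}
\newtheorem*{lemC}{Lemma C}

\begin{document}
\title[Sharp growth in the degree]{On the sharp growth in the degree of the Polynomial Carleson Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Carleson's theorem, polynomial phase, Stein's conjecture, Remez inequality.}
\subjclass[2020]{42A20, 42A50, 42B20.}

\begin{abstract}
We prove that the $L^p$ norm of the polynomial Carleson operator $C_d$ grows exactly like $\log d$, for every $1<p<\infty$. The best earlier upper bound was linear in $d$. For $p\ge2$ the norm is comparable to $p+\log d$, with absolute constants. The upper bounds hold for H\"older continuous Calder\'on--Zygmund kernels in any dimension, and they extend to Antonov's class near $L^1$ and to variation norms. The key step is a selection of representative phases in $O(\log d)$ rounds, each of which halves the degree up to which a phase is still undetermined.
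\end{abstract}
\maketitle

\section{\bf Introduction}

Let $d\ge1$ and let $\Q_d$ be the space of real polynomials of degree at most $d$. The polynomial Carleson operator acts on $1$-periodic $C^1$ functions by
\[
C_df(x):=\sup_{Q\in\Q_d}\Big|\,p.v.\int_{\TT}e^{iQ(y)}f(x-y)\,\frac{dy}{y}\Big|,\qquad \TT=[-\tfrac12,\tfrac12].
\]
We study it together with its analogue on $\R^n$. Fix $0<\tau\le1$ and a kernel $K$ such that, for $x\ne y$ and $|x-x'|\le|x-y|/2$,
\begin{equation}\label{K}
\begin{gathered}
|K(x,y)|\le|x-y|^{-n},\\
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\le\frac{|x-x'|^\tau}{|x-y|^{n+\tau}}.
\end{gathered}
\end{equation}
Assume also that
\begin{equation}\label{L2}
\|T_*h\|_2\le\|h\|_2,\qquad T_*h(x):=\sup_{0<\rho<\rho'}\Big|\int_{\rho<|x-y|<\rho'}K(x,y)h(y)\,dy\Big|.
\end{equation}
By Cotlar's inequality, these are the kernels of \cite{ZK} up to a constant factor. With $\Q_d$ now consisting of polynomials in $n$ variables, put
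\[
C_d^Kf:=\sup_{Q\in\Q_d}T_*(e^{iQ}f).
\]
Our main result determines how the norms of these operators depend on $d$.

\begin{theorem}\label{main}
The following hold with constants depending only on $n$ and $\tau$.

i) If $2\le p<\infty$, then $\|C_d^Kf\|_p\lesssim\big(p+\log(d+1)\big)\|f\|_p$.

ii) If $1<p\le2$ and $p'=p/(p-1)$, then
\[
\|C_d^Kf\|_{p,\infty}\lesssim p'\log(d+1)\|f\|_p,\qquad \|C_d^Kf\|_{p}\lesssim (p')^2\log(d+1)\|f\|_p .
\]

iii) The same bounds hold for $C_d$ on $\TT$, and their growth in $d$ is optimal:
\[
\|C_d\|_{L^p\to L^p}\approx p+\log(d+1)\qquad(2\le p<\infty),
\]
and $\|C_d\|_{L^p\to L^{s}}\approx_p\log(d+1)$ whenever $1<p<\infty$ and $1\le s\le p$.
\end{theorem}

Part ii) has the following consequence near $L^1$.

\begin{corollary}
If $f$ is supported in a cube $I$, equipped with normalized measure, then
\[
\|C_d^Kf\|_{L^{1,\infty}(I)}\lesssim\log(d+1)\,\|f\|_{L\log L\log\log\log L(I)} .
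\]
\end{corollary}

The method also controls variation norms. For an interval $\cR\subset(0,\infty)$ set
\[
V^r_{\cR}h(x):=\sup_{\rho_0<\dots<\rho_L\text{ in }\cR}\Big(\sum_{l=1}^{L}\Big|\int_{\rho_{l-1}<|x-y|<\rho_l}K(x,y)h(y)\,dy\Big|^r\Big)^{1/r},
\]
and write $V^r:=V^r_{(0,\infty)}$.

\begin{theorem}\label{var}
Let $1<p<\infty$ and $2<r_0<r<\infty$. Suppose that $V^{r_0}$ is bounded on $L^q(\R^n)$ for some $1<q<\min(p,2)$. Then
\[
\Big\|\sup_{Q\in\Q_d}V^r(e^{iQ}f)\Big\|_p\le C\log(d+1)\|f\|_p ,
\]
with $C$ independent of $d$ and $f$.
\end{theorem}

For the Hilbert kernel, $V^{r_0}$ is bounded on $L^q$ for all $r_0>2$ and $1<q<\infty$ \cite{CJRW}. In that case Theorem \ref{var} holds for all $r>2$, and it is optimal in $d$ because $V^r\ge T_*$.

\medskip
The boundedness of $C_1$ is the theorem of Carleson and Hunt \cite{Car,Hunt}. Stein conjectured that $C_d$ is bounded on $L^p$ for $1<p<\infty$, and Stein and Wainger \cite{SW} treated phases without a linear term. After the quadratic case \cite{Lie1}, Lie \cite{Lie0} proved that $C_d$ maps $L^p$ to $L^s$ for $1<s<p<\infty$. He then settled the conjecture for $n=1$ \cite{Lie2}, and Zorin-Kranich \cite{ZK} settled it for all $n$. These papers leave the dependence on $d$ unspecified. The explicit constant of \cite{BDJST} is exponential in a power of $d$.

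The best bound so far is due to Fragkos and Krause \cite{FK1}. For convolution kernels they obtain $O_p(d)$ for the maximal operator and $O_p\big(d+\sqrt{\log(r/(r-2))}\big)$ for the $r$-variation. In the other direction, Parissis \cite{Par} proved that
\[
\sup_{Q\in\Q_d}\Big|\,p.v.\int_\R e^{iQ(y)}\frac{dy}y\Big|\approx\log(d+1),
\]
as conjectured by Carbery, Wainger and Wright; see \cite{PP} for $n>1$. Theorem \ref{main} says that letting the polynomial depend on $x$ does not increase this order of growth.

For $d=n=1$, the weak type bound in ii) is due to Di Plinio and Fragkos \cite{DF}, with a second proof in \cite{FK2}, and the Corollary goes back to Antonov \cite{Ant}. We have not found either statement in the literature for $d\ge2$.

Three points remain open. A recent preprint \cite{OAI} proves convergence of Fourier series in $L\log L$; we do not reach that class for $C_d$. We do not know whether the product $p'\log(d+1)$ in ii) can be replaced by a sum. Finally, unlike \cite{FK1}, we do not obtain the sharp dependence on $r$ in Theorem \ref{var}.

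\medskip
The outer frame of the proof goes back to \cite{Car,Hunt}. One sorts the scales by the size of local coefficients, selects representative phases by a Bessel inequality, and applies an exponential estimate to each representative. Our version of this frame is closest to \cite{FK1,FK2}. There the selection is made once, and one must then discard a number of scales proportional to $d$ before a phase is close to its representative.

Here the selection is repeated. Suppose that a phase is known up to a polynomial of degree $m$. One more large coefficient, followed by a number of scales independent of $m$, determines it up to a polynomial of degree $m/2$. Halving the degree is also the mechanism in \cite{Par}, for a single phase. After $O(\log d)$ rounds the phase is determined, and the number of representatives is only a power of $d$. The second new point is an exponential estimate in which each large coefficient of the representative has a bounded additive cost.

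Sections 2 and 3 contain the notation and the discretization, and Section 4 treats the interaction between phases. Two propositions are stated in Section 5, used in Section 6 to prove Theorem \ref{main} and the Corollary, and proved in Section 7. Section 8 proves Theorem \ref{var}. The facts we need about polynomials are in the Appendix.

\section{\bf Notation and local norms of polynomials}

Cubes are half open, with sides parallel to the axes. We write $c_I$ for the center of $I$, $\ell(I)$ for its side, and $aI$ for its concentric dilate. A dyadic cube has \emph{generation} $k$ if its side is $2^{-k}$, and $I_k(x)$ is the cube of generation $k$ containing $x$. For a dyadic $I$, let $\hat I$ be its parent and let $\NN(I)$ be the family of the $6^n$ dyadic cubes of side $\ell(I)/2$ that tile $3I$. Then
\begin{equation}\label{geo}
J\in\NN(I)\quad\Longrightarrow\quad I\subset7J\quad\text{and}\quad3I\subset11J .
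\end{equation}

The mean of $h$ on $J$ is $\langle h\rangle_J$. We let $M$ be the uncentered maximal operator over cubes, and put $M_qf:=(M|f|^q)^{1/q}$ and $f_Q:=e^{iQ}f$. Outside Section 8, all constants $C$ and all implicit constants depend only on $n$ and $\tau$.

For a polynomial $R$, a cube $J$ and an integer $m\ge0$, define the seminorms
\[
\|R\|_{J,m}:=\sum_{|\beta|>m}\frac{|\partial^\beta R(c_J)|}{\beta!}\big(11\,\ell(J)\big)^{|\beta|},\qquad\|R\|_J:=\|R\|_{J,0}.
\]
On $3J$, the polynomial $R$ differs from its Taylor polynomial of degree $m$ at $c_J$ by at most $\|R\|_{J,m}$. Lemma C in the Appendix gives
\begin{equation}\label{mono}
\|R\|_{J',m}\le\|R\|_{J,m}\qquad\text{if }J'\subset J,
\end{equation}
and, for $g\ge1$,
\begin{equation}\label{decay}
\|R\|_{J',m}\le2^{(1-g)(m+1)}\|R\|_J\qquad\text{if }J'\subset11J,\ \ \ell(J')\le2^{-g}\ell(J).
\end{equation}

Put $\gamma:=\tau/2$. Let $\Phi(J)$ be the set of functions $\phi$ on $J$ with $|\phi|\le1$ and $|\phi(y)-\phi(y')|\le(|y-y'|/\ell(J))^\gamma$. If $J'\subset J$, restriction maps $\Phi(J)$ into $\Phi(J')$. The local coefficients of a function $h$ are
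\[
\omega_J(h):=\sup_{\phi\in\Phi(J)}\frac1{|J|}\Big|\int_Jh\phi\Big|,\qquad a_k(h,x):=\max_{J\in\NN(I_k(x))}\omega_J(h).
\]
They are seminorms in $h$, and $a_k(h,x)\le6^nMh(x)$.

\section{\bf Discretization}

As in \cite{Ler}, we truncate along tripled dyadic cubes:
\[
T_kh(x):=\int_{3I_k(x)\setminus3I_{k+1}(x)}K(x,y)h(y)\,dy .
\]
The cube $3I_k(x)$ lies between the balls about $x$ of radii $2^{-k}$ and $2\sqrt n\,2^{-k}$. The size bound in \eqref{K} therefore gives
\begin{equation}\label{compare}
\sup_{s\le t}\Big|\sum_{k=s}^tT_kh\Big|\le T_*h+CMh,\qquad T_*h\le\sup_{s\le t}\Big|\sum_{k=s}^tT_kh\Big|+CMh .
\end{equation}

\begin{lemma}\label{one}
We have $|T_kh(x)|\lesssim a_k(h,x)$. If $l\ge k+1$ and $x'\in I_l(x)$, then
\[
|T_kh(x)-T_kh(x')|\lesssim2^{-\gamma(l-k)}a_k(h,x).
\]
\end{lemma}

\begin{proof}
The domain of integration is the same for $x$ and $x'$. It is a union of cubes $J\in\NN(I_k(x))$ at distance at least $2^{-k-1}$ from $I_{k+1}(x)$. By \eqref{K}, on $I_{k+1}(x)\times J$ the kernel is $O(2^{kn})$, and it is $\tau$-H\"older in each variable with constant $O(2^{k(n+\tau)})$. Hence $K(x,\cdot)\in C2^{kn}\Phi(J)$, which proves the first claim.

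The function $D:=K(x,\cdot)-K(x',\cdot)$ satisfies $|D|\lesssim2^{kn}2^{-\tau(l-k)}$ and
\[
|D(y)-D(y')|\lesssim2^{kn}\min\big(2^{k-l},2^k|y-y'|\big)^\tau\le2^{kn}2^{-\gamma(l-k)}\big(2^k|y-y'|\big)^\gamma .
\]
Thus $D\in C2^{kn}2^{-\gamma(l-k)}\Phi(J)$, which proves the second.
\end{proof}

\section{\bf Measuring the interaction between phases}

The first lemma is a van der Corput estimate in inverse form. Its exponent involves the degree $m$ that is visible on the cube, and not the true degree.

\begin{lemma}\label{inverse}
There is $A=A(n,\tau)\ge1$ with the following property. Let $0<\ep\le\frac12$, $m\ge1$ and $\phi_1,\phi_2\in\Phi(J)$. If a real polynomial $R$ satisfies
\[
\|R\|_{J,m}\le\frac\ep2\qquad\text{and}\qquad\Big|\int_Je^{iR}\phi_1\overline{\phi_2}\Big|>\ep|J|,
\]
then $\|R\|_J\le\ep^{-Am}$.
\end{lemma}

\begin{proof}
We may take $J=[-\frac12,\frac12)^n$. Let $P$ be the Taylor polynomial of $R$ of degree $m$ at $0$, and let $\phi:=\phi_1\overline{\phi_2}$. Then $|\int_Je^{iP}\phi|>\ep/2$ and $\|R\|_J\le\|P\|_J+1$. Put
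\[
L:=\lceil(16/\ep)^{1/\gamma}\rceil,\qquad\lambda:=32(L+3m)/\ep,\qquad Z:=\{y\in J:|\partial_1P(y)|\le\lambda\}.
\]
Consider a segment of $J$ parallel to the first axis. Cut it into $L$ equal parts. Cut it also at the solutions of $\partial_1P=\lambda$, $\partial_1P=-\lambda$ and $\partial_1^2P=0$, ignoring an equation that holds identically on the segment. This gives at most $L+3m$ open intervals.

Each interval either lies in $Z$, or has $\partial_1P$ monotone with $|\partial_1P|>\lambda$. In the second case the first derivative test bounds the integral of $e^{iP}$ over the interval by $4/\lambda$. On each interval $\phi$ varies by at most $2L^{-\gamma}$. Integrating in the other variables, we get
\[
\frac\ep2<|Z|+2L^{-\gamma}+\frac{4(L+3m)}\lambda\le|Z|+\frac\ep4 .
\]
So $|Z|\ge\ep/4$, and Lemma A yields $\sup_J|\partial_1P|\le(16n/\ep)^m\lambda\le\ep^{-Cm}$. The same holds for the other partial derivatives. Hence $\sup_J|P-P(0)|\le\ep^{-Cm}$, and Lemma B completes the proof.
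\end{proof}

The second lemma is a Bessel inequality with a Carleson packing conclusion. The argument is that of \cite[Lemma 4]{FK2}.

\begin{lemma}\label{bessel}
Let $|h|\le1$ and $\theta>0$. Let $(J_\alpha)$ be finitely many dyadic cubes, with repetitions allowed, and let $|\psi_\alpha|\le\one_{J_\alpha}$. Suppose that
\[
\Big|\int h\psi_\alpha\Big|\ge\theta|J_\alpha|,\qquad\Big|\int\psi_\alpha\overline{\psi_{\alpha'}}\Big|\le\frac{\theta^2}4\min(|J_\alpha|,|J_{\alpha'}|)\quad(\alpha\ne\alpha').
\]
Then $\sum_{J_\alpha\subset I}|J_\alpha|\le2\theta^{-2}|I|$ for every dyadic $I$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the largest value of $|I|^{-1}\sum_{J_\alpha\subset I}|J_\alpha|$, and fix a cube $I$ attaining it. Put $S:=\Gamma|I|$. Multiplying by unimodular constants, we may assume $\int h\psi_\alpha>0$. The function $\psi:=\sum_{J_\alpha\subset I}\psi_\alpha$ satisfies
\[
\|\psi\|_2^2\le S+\frac{\theta^2}2\sum_{J_{\alpha'}\subset I}\ \sum_{J_\alpha\subset J_{\alpha'}}|J_\alpha|\le S\Big(1+\frac{\theta^2\Gamma}2\Big).
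\]
Also $\theta S\le\int h\psi\le|I|^{1/2}\|\psi\|_2$. Hence $\theta^2\Gamma\le1+\theta^2\Gamma/2$.
\end{proof}

\section{\bf The two main ingredients}

Fix $1<q\le2$, a function $f\in L^q_{loc}$, a finite set $\Q\subset\Q_d$, an integer $N\ge0$, and a dyadic cube $I_0$ of generation $0$. Put
\[
G:=\{x\in I_0:M_qf(x)\le6^{-n}\},\qquad\Delta:=C_0\,q'\log(d+1),
\]
where $C_0=C_0(n,\tau)$ is large; in particular $\Delta\ge1$. For $x\in G$ and every $k$,
\begin{equation}\label{good}
\langle|f|^q\rangle_J\le1\quad\text{for }J\in\NN(I_k(x)),\qquad\text{and so}\quad a_k(f_Q,x)\le1 .
\end{equation}

The first proposition says that a phase with many large coefficients is close to a member of a short list. It is the only source of the dependence on $d$.

\begin{proposition}\label{list}
For every integer $j\ge1$ there is a finite family $\LL_j$ of pairs $(I,P)$, where $I\subset I_0$ is dyadic of generation at most $N$ and $P\in\Q$, such that:

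1) $\sum_{(I,P)\in\LL_j}|I|\le2^{j\Delta}$.

2) Let $x\in G$, $Q\in\Q$ and $0\le k\le N$. If $a_l(f_Q,x)>2^{-j}$ for more than $j\Delta$ values of $l\in[0,k]$, then some $(I,P)\in\LL_j$ satisfies
\[
I_k(x)\subset I\qquad\text{and}\qquad\|Q-P\|_{I_k(x)}\le2^{-j-1}.
\]
\end{proposition}

The second proposition involves no polynomials. Given $h\in L^1_{loc}$ and $\sigma>0$, call the generation $k$ \emph{heavy} at $x$ if $a_k(h,x)>\sigma$, and \emph{light} otherwise. This depends only on $I_k(x)$, so we apply the same words to that cube.

\begin{proposition}\label{tree}
Let $I$ be a dyadic cube of generation $s\le N$. For $x\in I$ and $s\le t\le N$, let $\nu_t(x)$ be the number of heavy $k\in[s,t]$, and let
\[
S_t(x):=\sum_{s\le k\le t,\ k\text{ light}}T_kh(x).
\]
There is $C_2=C_2(n,\tau)$ such that, for every real $u$,
\[
\big|\{x\in I:\ |S_t(x)|>C_2\sigma(u+2\nu_t(x))\text{ for some }t\}\big|\le2^{1-u}|I| .
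\]
\end{proposition}

Both proofs are given in Section 7.

\section{\bf Proof of Theorem \ref{main}}

\subsection{The local estimate}\label{sec:local}
In the setting of Section 5 we claim that, for $u\ge1$,
\begin{equation}\label{local}
\Big|\Big\{x\in G:\ \max_{Q\in\Q}\ \max_{0\le s\le t\le N}\Big|\sum_{k=s}^tT_kf_Q(x)\Big|>C(\Delta+u)\Big\}\Big|\le2^{-u}|I_0| .
\end{equation}

For each $j\ge1$ and each $(I,P)\in\LL_j$, apply Proposition \ref{tree} with $h=f_P$, with $\sigma=2^{1-j}$, and with $u$ replaced by $u_j:=j\Delta+j+u+1$. Let $E$ be the union of the resulting exceptional sets. Then
\[
|E|\le\sum_{j\ge1}2^{j\Delta}2^{1-u_j}=2^{-u}.
\]
Fix $x\in G\setminus E$ and $Q\in\Q$. Write $I_k:=I_k(x)$ and $a_k(P):=a_k(f_P,x)$.

\medskip\noindent\emph{Blocks.} For $0\le k\le N$, let $j(k)$ be the least $j\ge1$ for which some $(I,P)\in\LL_j$ satisfies
\begin{equation}\label{capture}
I_k\subset I\qquad\text{and}\qquad\|Q-P\|_{I_k}\le2^{-j}.
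\end{equation}
Put $j(k):=\infty$ if there is no such $j$. By \eqref{mono}, $j(k)$ is nonincreasing in $k$. So each block $B_j:=\{k:j(k)=j\}$ is an interval of integers.

\medskip\noindent\emph{Exceptional generations.} Call $k$ \emph{exceptional} if $a_k(Q)>2^{1-j(k)}$, where $2^{-\infty}=0$. By \eqref{good}, such a $k$ satisfies $2^{-m}<a_k(Q)\le2^{1-m}$ for an integer $m$ with $1\le m<j(k)$. A given $m$ occurs for at most $m\Delta$ exceptional generations. Otherwise Proposition \ref{list}, applied at the last of them, would give $j(k)\le m$. Therefore, for every $\kappa>0$,
\begin{equation}\label{exc}
\sum_{k\text{ exceptional}}a_k(Q)^\kappa\le\Delta\sum_{m\ge1}m\,2^{(1-m)\kappa}.
\end{equation}
Every $k\in B_\infty$ is exceptional or has $a_k(Q)=0$. By Lemma \ref{one}, this block contributes $O(\Delta)$.

\medskip\noindent\emph{One block.} Let $B_j\neq\emptyset$ with $j<\infty$, and let $s_j:=\min B_j$. Choose $(I,P)\in\LL_j$ satisfying \eqref{capture} for $k=s_j$. By \eqref{mono} and \eqref{decay},
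\[
\|Q-P\|_{I_k}\le2^{-j}\min(1,2^{1+s_j-k})\qquad(k\in B_j).
\]
Hence, with $\zeta:=e^{i(Q-P)(x)}$,
\begin{equation}\label{replace}
|f_Q-\zeta f_P|\le2^{2-j}\,2^{s_j-k}|f|\quad\text{on }3I_k\qquad(k\in B_j).
\end{equation}

From now on, heavy and light refer to $h=f_P$ and $\sigma=2^{1-j}$. We claim that
\begin{equation}\label{few}
\text{at most $j\Delta$ generations in $[0,\max B_j]$ are heavy at }x.
\end{equation}
For $j=1$ there are none, by \eqref{good}. Suppose that $j\ge2$ and \eqref{few} fails, and let $k:=\max B_j$. Proposition \ref{list}, applied to $P$ at level $j-1$, gives $(I',P')\in\LL_{j-1}$ with $I_k\subset I'$ and $\|P-P'\|_{I_k}\le2^{-j}$. Then $\|Q-P'\|_{I_k}\le2^{1-j}$. So $j(k)\le j-1$, a contradiction.

Let $B\subset B_j$ be an interval. Since $x\notin E$, subtracting two of the sums $S_t(x)$ and using \eqref{few} gives
\begin{equation}\label{light}
\Big|\sum_{k\in B,\ k\text{ light}}T_kf_P(x)\Big|\lesssim2^{-j}(j\Delta+u).
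\end{equation}
By \eqref{replace}, \eqref{good} and Lemma \ref{one}, replacing $\zeta f_P$ by $f_Q$ in this sum costs $O(2^{-j})$. For each of the at most $j\Delta$ heavy $k\in B$ we use $|T_kf_Q(x)|\lesssim a_k(Q)$. Here $a_k(Q)\le2^{1-j}$ unless $k$ is exceptional. Altogether,
\[
\Big|\sum_{k\in B}T_kf_Q(x)\Big|\lesssim2^{-j}(j\Delta+u)+\sum_{k\in B,\ k\text{ exceptional}}a_k(Q).
\]
Take $B=B_j\cap[s,t]$, sum over $j$, and use \eqref{exc} with $\kappa=1$. This proves \eqref{local}.

The class of kernels is invariant under dilations. So \eqref{local} holds for a dyadic cube of any generation $k_0$, with the range $k_0\le s\le t\le N$.

\subsection{The upper bounds}\label{sec:upper}
We use the usual good-$\lambda$ argument for maximal modulations; compare \cite{GMS}. Let $p\ge q$ and $f\in L^p(\R^n)$. For integers $N_0\le N$ put
\[
Tf:=\max_{Q\in\Q}\ \max_{N_0\le s\le t\le N}\Big|\sum_{k=s}^tT_kf_Q\Big| .
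\]
Since $Tf\lesssim(N-N_0+1)Mf$, we have $Tf\in L^p$. For $\lambda>0$, the set $\Omega:=\{Tf>\lambda\}$ thus has finite measure. By Lemma \ref{one} it is a union of dyadic cubes.

Let $I$ be a maximal dyadic cube in $\Omega$, of generation $k_0$, and choose $x'\in\hat I\setminus\Omega$. Let $x\in I$. By Lemma \ref{one}, the term $k=k_0-1$ is $O(Mf(x))$, and the terms $k\le k_0-2$ may be evaluated at $x'$ with total error $O(Mf(x))$. Hence
\[
Tf(x)\le\lambda+CMf(x)+\max_{Q\in\Q}\ \max_{k_0\le s\le t\le N}\Big|\sum_{k=s}^tT_kf_Q(x)\Big| ,
\]
where the last term is absent if $k_0>N$. Let $\eta:=c/(\Delta+u)$, with $c=c(n,\tau)$ small. Apply \eqref{local} on $I$ to $f/(6^n\eta\lambda)$ and sum over $I$. We obtain
\[
|\{Tf>2\lambda,\ M_qf\le\eta\lambda\}|\le2^{-u}|\{Tf>\lambda\}| .
\]

Take $u=p+1$, and let $X$ be $L^p$ or $L^{p,\infty}$. Then
\[
2^{-p}\|Tf\|_X^p\le2^{-p-1}\|Tf\|_X^p+\eta^{-p}\|M_qf\|_X^p ,
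\]
so $\|Tf\|_X\le4\eta^{-1}\|M_qf\|_X$. Let $N_0\to-\infty$ and $N\to\infty$, and let $\Q$ increase to the set of elements of $\Q_d$ with rational coefficients. Each truncated integral is continuous in $Q$. By \eqref{compare} and monotone convergence,
\begin{equation}\label{CF}
\|C_d^Kf\|_X\lesssim\big(q'\log(d+1)+p\big)\|M_qf\|_X .
\end{equation}

For $p\ge2$ take $q=3/2$. Then $\|M_qf\|_p\lesssim\|f\|_p$, which gives i). For $p\le2$, the choice $q=p$ gives the weak type bound in ii). The choice $q=(1+p)/2$ has $q'\le2p'$ and $\|M_qf\|_p\lesssim p'\|f\|_p$, which gives the strong bound.

Finally, let $K(x,y)=c/(x-y)$, with $c$ a small absolute constant. On $\TT$ we have $C_df\le c^{-1}C_d^K(f\one_{[-1,1]})$. This gives the upper bounds in iii).

\subsection{The lower bounds}
The logarithmic lower bound is due to Parissis \cite{Par}; we include a short proof. Let $m:=\lfloor(d-1)/2\rfloor$ and
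\[
Q(y):=\int_0^y(1-t^2)^m\,dt\Big/\int_0^1(1-t^2)^m\,dt .
\]
This polynomial is odd, belongs to $\Q_d$, and increases from $0$ to $1$ on $[0,1]$. The denominator is $O((m+1)^{-1/2})$. At $y_0:=\frac14(m+1)^{-1/2}$ the numerator is at least $y_0(1-my_0^2)\ge y_0/2$. So $Q\gtrsim1$ on $[y_0,1]$, and for every $x$
\[
C_d1(x)\ge2\int_0^{1/2}\frac{\sin Q(y)}y\,dy\gtrsim\log\frac1{2y_0}\gtrsim\log(d+1).
\]
The phase $Q(x_1-y_1)$, tested on the indicator of a ball, shows in the same way that the logarithm is needed for the Riesz kernel $(x_1-y_1)|x-y|^{-n-1}$ in every dimension.

The phase $0$ gives a bounded linear operator on $L^p(\TT)$. It maps the periodic extension of $\one_{[-1/2,0]}$ to a function that is at least $\log\frac1{4x}$ on $(0,\frac14)$. Its norm, and hence that of $C_d$, is therefore $\gtrsim p$. This completes the proof of Theorem \ref{main}. \qed

\subsection{Proof of the Corollary}
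This is a standard extrapolation; compare \cite{Ant,DF}. We may assume that $|I|=1$ and
\[
\int_I|f|\log(e+|f|)\log\log\log(e^{e^e}+|f|)\le1 .
\]
Let $f^{(0)}$ be the part of $f$ where $|f|\le4$. For $j\ge1$, let $f^{(j)}$ be the part where $2^{2^j}<|f|\le2^{2^{j+1}}$. If $p'=2^{j+1}$, then
\[
\|f^{(j)}\|_p\le2\|f^{(j)}\|_1^{1/p}\le4\big(\|f^{(j)}\|_1+2^{-p'}\big).
\]
Since $|I|=1$, part ii) gives
\[
\|C_d^Kf^{(j)}\|_{L^{1,\infty}(I)}\lesssim\log(d+1)\,2^j\big(\|f^{(j)}\|_1+2^{-2^{j+1}}\big).
\]
Now use the log-convexity of weak $L^1$ \cite{Kal}, which states that
\[
\Big\|\sum_{j\ge0}g_j\Big\|_{1,\infty}\lesssim\sum_{j\ge0}\log(j+2)\|g_j\|_{1,\infty}.
\]
Our normalization gives $\sum_j2^j\log(j+2)\|f^{(j)}\|_1\lesssim1$, and the Corollary follows. \qed

\section{\bf The proofs of Propositions \ref{list} and \ref{tree}}

\subsection*{Proof of Proposition \ref{list}}
Set
\[
\sigma:=2^{-j},\qquad\Lambda:=(2/\sigma)^{1/(q-1)},\qquad\theta:=\frac\sigma{2\Lambda}=(\sigma/2)^{q'},\qquad\ep:=\theta^2/4 .
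\]
Let $g$ be the least integer with $2^{2-g}\le\ep^{2A+2}$, where $A$ is from Lemma \ref{inverse}. Then $\log(1/\ep)\lesssim q'j$ and $2\le g\lesssim q'j$.

The construction has $b:=\lfloor\log_2d\rfloor+1$ rounds, with degrees $m_\mu:=\lfloor2^{-\mu}d\rfloor$. Note that
\begin{equation}\label{degrees}
m_0=d,\qquad m_{b-1}=1,\qquad2(m_\mu+1)>m_{\mu-1}.
\end{equation}

Call a dyadic cube $J\subset3I_0$ \emph{admissible} if $2^{-N-1}\le\ell(J)\le\frac12$ and $\langle|f|^q\rangle_J\le1$. Let $h:=\Lambda^{-1}f\one_{\{|f|\le\Lambda\}}$, so that $|h|\le1$. On an admissible cube, the mean of $|f|\one_{\{|f|>\Lambda\}}$ is at most $\Lambda^{1-q}=\sigma/2$. Hence
\begin{equation}\label{trunc}
J\text{ admissible and }\omega_J(f_Q)>\sigma\quad\Longrightarrow\quad\omega_J(h_Q)>\theta .
\end{equation}

\medskip\noindent\emph{Selection.} Start with $\LL^0:=\{(I_0,0)\}$. Let $1\le\mu\le b$, put $m:=m_{\mu-1}$, and fix $(I,P)\in\LL^{\mu-1}$. A \emph{candidate} for $(I,P)$ is a pair $(J,Q)$, with $J$ admissible and $Q\in\Q$, such that
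\[
J\subset11I,\qquad\ell(J)\le\ell(I),\qquad\omega_J(f_Q)>\sigma,\qquad\|Q-P\|_{J,m}\le\ep/4 .
\]
There are finitely many candidates. Go through them in order of nonincreasing side. Keep $(J,Q)$ unless a candidate $(J',Q')$ that has already been kept satisfies
\begin{equation}\label{covered}
J\subset J'\qquad\text{and}\qquad\|Q-Q'\|_J\le\ep^{-Am}.
\end{equation}
Let $\LL^\mu$ be the union, over $(I,P)\in\LL^{\mu-1}$, of the families of kept candidates. Every candidate $(J,Q)$ then satisfies \eqref{covered} for some $(J',Q')\in\LL^\mu$, possibly itself.

\medskip\noindent\emph{Counting.} Fix $(I,P)\in\LL^{\mu-1}$. For each kept candidate $(J,Q)$, use \eqref{trunc} to choose $\phi\in\Phi(J)$ such that $\psi:=e^{iQ}\phi\one_J$ has $|\int h\psi|\ge\theta|J|$.

Suppose that $(J,Q)$ was kept after $(J',Q')$ and that the two cubes meet. Then $J\subset J'$, and $\|Q-Q'\|_J>\ep^{-Am}$. On the other hand, \eqref{mono} gives
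\[
\|Q-Q'\|_{J,m}\le\|Q-P\|_{J,m}+\|Q'-P\|_{J',m}\le\ep/2 .
\]
By Lemma \ref{inverse}, the corresponding functions satisfy $|\int\psi\overline{\psi'}|\le\ep|J|$.

Apply Lemma \ref{bessel} in each of the $11^n$ dyadic cubes of side $\ell(I)$ that tile $11I$. The kept candidates for $(I,P)$ have total measure at most $2\cdot11^n\theta^{-2}|I|$. By induction,
\[
\sum_{(I,P)\in\LL^b}|I|\le\big(2\cdot11^n\theta^{-2}\big)^b .
\]
Let $\LL_j$ consist of the pairs $(I',P)$ for which $(I,P)\in\LL^b$ and $I'\subset7I\cap I_0$ is dyadic with $\ell(I')=\ell(I)\ge2^{-N}$. If $C_0$ is large, then
\[
7^n\big(2\cdot11^n\theta^{-2}\big)^b\le2^{j\Delta}\qquad\text{and}\qquad bg\le j\Delta .
\]
The first inequality proves 1).

\medskip\noindent\emph{Halving the degree.} Let $x,Q,k$ be as in 2). More than $bg$ generations $l\in[0,k]$ have $a_l(f_Q,x)>\sigma$. Among them choose $k_1<\dots<k_b$ with $k_{\mu+1}\ge k_\mu+g$ and $k\ge k_b+g$. Choose $J_\mu\in\NN(I_{k_\mu}(x))$ with $\omega_{J_\mu}(f_Q)>\sigma$. These cubes are admissible by \eqref{good}.

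We show by induction that for $1\le\mu\le b$ there is $(I^\mu,P^\mu)\in\LL^\mu$ with
\begin{equation}\label{induct}
J_\mu\subset I^\mu\qquad\text{and}\qquad\|Q-P^\mu\|_{J_\mu}\le\ep^{-Am_{\mu-1}} .
\end{equation}
Since $\|Q\|_{J_1,d}=0$, the pair $(J_1,Q)$ is a candidate for $(I_0,0)$. This gives the case $\mu=1$.

Assume \eqref{induct} for some $\mu<b$. By \eqref{geo},
\[
J_{\mu+1}\subset3I_{k_\mu}(x)\subset11J_\mu\subset11I^\mu ,
\]
and $\ell(J_{\mu+1})\le2^{-g}\ell(J_\mu)$. So \eqref{decay} and \eqref{degrees} give
\[
\|Q-P^\mu\|_{J_{\mu+1},m_\mu}\le\ep^{(2A+2)(m_\mu+1)}\,\ep^{-Am_{\mu-1}}\le\ep^2\le\ep/4 .
\]
Thus $(J_{\mu+1},Q)$ is a candidate for $(I^\mu,P^\mu)$, and \eqref{induct} follows for $\mu+1$.

Finally, $I_k(x)\subset7J_b\subset7I^b$ and $\ell(I_k(x))\le2^{1-g}\ell(J_b)$. Since $m_{b-1}=1$, \eqref{decay} gives
\[
\|Q-P^b\|_{I_k(x)}\le2^{2-g}\ep^{-A}\le\ep\le\sigma/2 .
\]
Let $I'$ be the dyadic cube of side $\ell(I^b)$ that contains $x$. The pair $(I',P^b)$ lies in $\LL_j$ and proves 2). \qed

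\subsection*{Proof of Proposition \ref{tree}}
Let $\cS$ be the family of dyadic cubes $I'\subset I$, of generation at most $N$, such that $I'$ and all its ancestors inside $I$ are light. It is empty if $I$ is heavy. For $x\in I$ put
\[
U(x):=\max\big\{|S_t(x)|:I_t(x)\in\cS\big\},
\]
with $U:=0$ if $\cS=\emptyset$.

\medskip\noindent\emph{Step 1: $\int_IU\lesssim\sigma|I|$.} Assume $\cS\neq\emptyset$ and let $\cS^*:=\bigcup_{I'\in\cS}\NN(I')$. This family contains the siblings of each of its cubes. It also contains the parent of each of its cubes of side less than $\ell(I)/2$. Hence its minimal cubes $W$ tile $3I$, and every member of $\cS^*$ is a union of them. Each $W$ has $\omega_W(h)\le\sigma$. In particular, $h_0:=\sum_W\langle h\rangle_W\one_W$ satisfies $|h_0|\le\sigma\one_{3I}$.

Let $I_t(x)\in\cS$. For $s\le k\le t$, the set $3I_k(x)\setminus3I_{k+1}(x)$ is a union of cubes $W$ with $\ell(W)\le2^{-k-1}$ and $|x-c_W|\approx2^{-k}$. For such a cube, the H\"older bound used in Lemma \ref{one} gives
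\[
K(x,\cdot)-\langle K(x,\cdot)\rangle_W\in C\ell(W)^\tau2^{k(n+\tau)}\Phi(W).
\]
Therefore
\begin{align*}
\Big|\int_WK(x,\cdot)(h-h_0)\Big|&=\Big|\int_W\big(K(x,\cdot)-\langle K(x,\cdot)\rangle_W\big)h\Big|\\
&\lesssim\sigma\Big(1+\frac{|x-c_W|}{\ell(W)}\Big)^{-n-\tau}.
\end{align*}
Together with \eqref{compare} for $h_0$, this yields
\[
U(x)\lesssim T_*h_0(x)+\sigma+\sigma\sum_W\Big(1+\frac{|x-c_W|}{\ell(W)}\Big)^{-n-\tau}.
\]
Integrate over $I$, using Cauchy--Schwarz and \eqref{L2} for the first term, and $\sum_W|W|=3^n|I|$ for the last.

\medskip\noindent\emph{Step 2: bad cubes.} Let $J$ be a cube of generation $t+1$ with $\hat J\in\cS$. By Lemma \ref{one}, $S_t$ varies by $O(\sigma)$ on $J$. Call $J$ \emph{bad} if $\sup_J|S_t|>C_1\sigma$. If $C_1$ is large, then $U>C_1\sigma/2$ on every bad cube. By Step 1, we can fix $C_1$ so that the bad cubes cover at most a quarter of $I$. Fix $C_2$ so that $|T_kh(x)|\le(C_2-C_1)\sigma$ whenever $k$ is light at $x$.

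\medskip\noindent\emph{Step 3: induction.} Define on $I$
\[
F_I:=\max_{s\le t\le N}\Big(\frac{|S_t|}{C_2\sigma}-2\nu_t\Big),
\]
and put $F_J:=0$ for cubes $J$ of generation $N+1$. We prove that $|\{F_I>u\}|\le2^{1-u}|I|$ for all $u$, by downward induction on the generation. This is trivial for generation $N+1$, and it is trivial for $u\le1$. So let $u>1$.

The \emph{stopping cubes} are the maximal dyadic $J\subsetneq I$, of generation at most $N+1$, that are bad or have a heavy parent. At a point outside them, all generations in $[s,N]$ are light and $|S_t|\le C_1\sigma$ for all $t$. So $F_I\le1$ there.

Let $J$ be a stopping cube of generation $t_0+1$. By maximality, on $J$ all generations in $[s,t_0)$ are light, and $|S_t|\le C_1\sigma$ for $t<t_0$. Hence $|S_{t_0}|\le C_2\sigma$. For $t>t_0$, the quantities $S_t-S_{t_0}$ and $\nu_t-\nu_{t_0}$ are those attached to the cube $J$. Thus, on $J$,
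\[
F_I\le\max(1,F_J+1)\ \text{ if $\hat J$ is light},\qquad F_I\le\max(1,F_J-1)\ \text{ if $\hat J$ is heavy}.
\]
A stopping cube with a light parent is bad. By the induction hypothesis and Step 2,
\[
|\{F_I>u\}|\le2^{2-u}\cdot\tfrac14|I|+2^{-u}|I|=2^{1-u}|I| .
\]
This is the assertion of the proposition. \qed

\section{\bf The variational estimate}

We now prove Theorem \ref{var}. In this section constants may depend on all its parameters and on the $L^q$ norm of $V^{r_0}$, but not on $d$. All functions lie in $L^p$.

For a path $Y$ on an interval, write $v_r(Y)$ for its $r$-variation and $v_\infty(Y)$ for its largest increment. Thus $V^r_\cR h(x)$ is the $r$-variation on $\cR$ of the path
\[
\rho\mapsto\int_{|x-y|>\rho}K(x,y)h(y)\,dy .
\]
Variation is subadditive over adjacent intervals, and
\begin{equation}\label{interp}
v_r\le v_\infty^{1-r_1/r}\,v_{r_1}^{r_1/r}\qquad(1\le r_1\le r).
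\end{equation}
We keep the setting of Section 5, and put $\cR_k:=[2^{-k-1},2^{-k}]$ and $\kappa:=1/(2q'r')$.

\begin{lemma}\label{vlem}
a) If $|h|=|f|$, $x\in G$ and $\rho\in\cR_k$, then
\[
\Big|\int_{3I_k(x)\setminus B(x,\rho)}K(x,y)h(y)\,dy\Big|+V^r_{\cR_k}h(x)\lesssim a_k(h,x)^\kappa .
\]

b) If $x,x'$ lie in a cube $I$ and $\cR\subset[\ell(I),\infty)$, then $V^r_\cR h(x)\le V^r_\cR h(x')+CM_qh(x)$. The same holds with $r_0$ in place of $r$.

c) If $|h|=|f|$, $I\subset I_0$ is dyadic, and $u\ge0$ is an integer, then
\[
\big|\{x\in I\cap G:V^{r_0}_{(0,\ell(I)]}h(x)>C_4u\}\big|\le2^{-u}|I| .
\]
\end{lemma}

\begin{proof}
a) Let $0<\delta\le1$. Replace the indicator of $\{|x-y|\ge\rho\}$ by the function that is $0$ on $B(x,\rho)$, is $1$ outside $B(x,(1+\delta)\rho)$, and is linear in $|x-y|$ in between. By H\"older's inequality and \eqref{good}, the error is $O(\delta^{1/q'})$. The new integral is $O(\delta^{-1}a_k(h,x))$. Taking $\delta=a_k(h,x)^{1/2}$, or letting $\delta\to0$ if this vanishes, bounds the integral by $Ca_k(h,x)^{1/(2q')}$. Since $V^1_{\cR_k}h(x)\lesssim1$, the variation bound follows from \eqref{interp} with $r_1=1$.

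b) Radii between $\ell(I)$ and $4\sqrt n\,\ell(I)$ contribute $O(Mh(x))$ at either point. For larger radii, the difference of the two paths is
\[
\int_{|x'-y|>\rho}\big(K(x,y)-K(x',y)\big)h(y)\,dy+\int K(x,y)\big(\one_{|x-y|>\rho}-\one_{|x'-y|>\rho}\big)h(y)\,dy .
\]
The first term has $v_1\lesssim Mh(x)$, by \eqref{K}. On a dyadic range $\rho\approx2^m\ell(I)$, the second term has $v_1\lesssim Mh(x)$, and H\"older's inequality gives $v_\infty\lesssim2^{-m/q'}M_qh(x)$. Apply \eqref{interp} and sum over $m$.

c) Write $W_I:=V^{r_0}_{(0,\ell(I)]}h$, and assume that $I$ meets $G$. On $I$, this function depends only on $h\one_{3I}$. By the $L^q$ bound, the set $Z:=\{x\in I:W_I(x)>C_3\}$ has measure at most $2^{-n-2}|I|$ if $C_3$ is large.

Consider the maximal dyadic $J\subset I$ with $|J\cap Z|>2^{-n-1}|J|$. They cover $Z$ up to a null set, their total measure is at most $|I|/2$, and each contains a point outside $Z$. By b), $W_I\le W_J+C_4$ on $J\cap G$, for a constant $C_4\ge C_3$. The claim follows by induction on $u$.
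\end{proof}

We repeat the argument of Section \ref{sec:local}. For each $(I,P)\in\LL_j$, add to $E$ the set in Lemma \ref{vlem}c) with $h=f_P$ and parameter $\lceil u_j\rceil$. Now $|E|\le2^{1-u}$. Fix $x\in G\setminus E$ and $Q\in\Q$. By Lemma \ref{vlem}a) and \eqref{exc}, the radii in $\bigcup_{k\in B_\infty}\cR_k$ contribute $O(\Delta)$ to the variation.

Consider a block $B_j$ with $j<\infty$, its polynomial $P$, and the radii in $\bigcup_{k\in B_j}\cR_k$. By \eqref{replace}, passing from $f_Q$ to $\zeta f_P$ costs $O(2^{-j})$ in $v_1$. Write the path of $f_P$ as $Y_1+Y_2$, where $Y_1$ is constant on $\cR_k$ for light $k$, and $Y_2$ is constant on $\cR_k$ for heavy $k$.

By \eqref{replace} we have $a_k(P)\le a_k(Q)+2^{2-j}$ on $B_j$. So \eqref{few} and Lemma \ref{vlem}a) give
\[
v_1(Y_1)\lesssim j\Delta,\qquad v_r(Y_1)\lesssim2^{-j\kappa}j\Delta+\sum_{k\in B_j,\ k\text{ exceptional}}a_k(Q)^\kappa .
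\]
Since $x\notin E$, the first bound implies $v_{r_0}(Y_2)\lesssim j\Delta+u$.

An increment of $Y_2$ is a sum of at most $j\Delta+1$ integrals over annuli, one for each run of consecutive light generations. By Lemmas \ref{one} and \ref{vlem}a), each such integral differs by $O(2^{-j\kappa})$ from the sum of $T_kf_P(x)$ over its run. Hence \eqref{light} gives $v_\infty(Y_2)\lesssim2^{-j\kappa}(j\Delta+u)$. By \eqref{interp},
\[
v_r(Y_2)\lesssim2^{-j\kappa(1-r_0/r)}(j\Delta+u).
\]
Summing over $j$ and using \eqref{exc}, we obtain
\[
\Big|\Big\{x\in G:\max_{Q\in\Q}V^r_{[2^{-N-1},1]}f_Q(x)>C(\Delta+u)\Big\}\Big|\le2^{1-u}|I_0| .
\]

Now run the argument of Section \ref{sec:upper} for $Tf:=\max_{Q\in\Q}V^r_{[2^{-N-1},2^{-N_0}]}f_Q$, with $u=p+2$. This function is lower semicontinuous, so $\{Tf>\lambda\}$ is again a union of dyadic cubes. Lemma \ref{vlem}b), applied to $\hat I$, replaces Lemma \ref{one} for radii larger than $\ell(\hat I)$. Radii between $\ell(I)$ and $\ell(\hat I)$ contribute $O(Mf(x))$. We get $\|Tf\|_p\lesssim\Delta\|M_qf\|_p\lesssim\log(d+1)\|f\|_p$, and monotone convergence proves Theorem \ref{var}. \qed

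\section{\bf Appendix - Growth of polynomials}

The first result is the multidimensional Remez inequality of Brudnyi and Ganzburg \cite{BG}.

\begin{lemA}
Let $J\subset\R^n$ be a cube, let $Z\subset J$ have positive measure, and let $P$ be a real polynomial of degree at most $m$. Then
\[
\sup_J|P|\le\Big(\frac{4n|J|}{|Z|}\Big)^m\sup_Z|P| .
\]
\end{lemA}

\begin{lemB}
If $P$ has degree at most $m$ and $J=[-\frac12,\frac12)^n$, then
\[
\|P\|_J\le(11\cdot10^n)^m\sup_J|P-P(0)| .
\]
\end{lemB}

\begin{proof}
Consider a polynomial of one variable and degree at most $m$ that is bounded by $1$ on $[-\frac12,\frac12]$. By Bernstein's growth inequality it is bounded by $(2+\sqrt5)^m\le5^m$ on the unit circle, and hence so are its coefficients. Applying this in each variable, we see that the coefficients of $P-P(0)$ are at most $5^{nm}\sup_J|P-P(0)|$. There are at most $(m+1)^n\le2^{nm}$ of them, and each has weight at most $11^m$ in $\|P\|_J$.
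\end{proof}

\begin{lemC}
The inequalities \eqref{mono} and \eqref{decay} hold.
\end{lemC}

\begin{proof}
Let $w>0$ satisfy $|c_{J'}-c_J|_\infty+w\le11\ell(J)$. Expand a monomial $(y-c_J)^\beta$ in powers of $y-c_{J'}$, and give weight $w^{|\beta'|}$ to the term of index $\beta'$. By the binomial theorem, the weighted sum of the moduli of the coefficients is at most $(11\ell(J))^{|\beta|}$. Monomials with $|\beta|\le m$ produce no terms of degree larger than $m$. Therefore
\[
\sum_{|\beta'|>m}\frac{|\partial^{\beta'}R(c_{J'})|}{\beta'!}\,w^{|\beta'|}\le\|R\|_{J,m}.
\]
If $J'\subset J$, we may take $w=11\ell(J')$, which gives \eqref{mono}. If $J'\subset11J$, we may take $w=11\ell(J)/2$. Then $11\ell(J')\le2^{1-g}w$, which gives \eqref{decay}.
\end{proof}

\end{document}
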